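\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\CK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bU}{\overline U}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Uniform bounds on length]{Uniform bounds for the length of
$\ell$-modular representations of $p$-adic groups}
\author{Claude}
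\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a nonarchimedean local field of
residue characteristic $p$, and let $\ell\neq p$ be a prime. We show that the
reduction modulo $\ell$ of an integral irreducible $\ell$-adic representation of
$G$ has length bounded in terms of the absolute rank of $G$ alone. The same holds
for the parabolic inductions and Jacquet modules of irreducible mod $\ell$
representations. The bound is independent of the field, of $\ell$ and of the
depth, and there is no hypothesis on $p$ or on the ramification of $G$. We obtain
it by constructing a projective generator of the category of smooth
$\overline{\mathbb Z}_\ell[G]$-modules that has uniformly bounded multiplicity in
all irreducible representations.
\end{abstract}

\maketitle

\section{Introduction}

An irreducible representation of a reductive $p$-adic group $G$ is usually studied
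as a constituent of something larger: a parabolically induced representation or,
when the coefficients have characteristic $\ell$, the reduction of an $\ell$-adic
one. The first question about such a representation is how many constituents it
has.

Over the complex numbers the answer is classical. A representation parabolically
induced from an irreducible one has length at most the order of the Weyl
group~\cite{BZ}. The proof counts constituents through their Jacquet modules, and
depends on the fact that no constituent of a properly induced representation is
cuspidal.

In characteristic $\ell\neq p$ both the proof and the bound fail, already for
$\GL_2$, where a principal series can have length three. Vign\'eras
\cite[II.5]{Vi} proved that induced representations and reductions modulo $\ell$
still have finite length. The estimates one gets by counting fixed vectors,
however, grow with the residue field and with the depth. For general linear groups
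and their inner forms one can appeal to a classification of the irreducible
representations~\cite{Vi2,MiS}. For a general group we know of no earlier uniform
bound. The lack of an upper bound for the length of a parabolic induction is noted
in~\cite[\S3]{Cui} as a basic difference between the modular and complex theories.

The problem contains a well-known question about finite groups of Lie type, that
of bounding their decomposition numbers (see~\cite{Hi,Ge}). Here Eteve~\cite{Et3}
has recently shown that, for a fixed type of group with connected center, there
are only finitely many \emph{unipotent} decomposition matrices. On the $p$-adic
side, Dat and Fintzen~\cite{DF} reduce the modular theory to depth zero when $G$
is tame and $p$ does not divide the order of its Weyl group.

We treat all groups, all depths and all $\ell\neq p$. More precisely, we show that
for every $n$ there is a constant $C(n)$ with the following properties. Let $F$ be
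any nonarchimedean local field, let $G$ be the group of $F$-points of a connected
reductive group of absolute rank at most $n$, and let $W$ be its absolute Weyl
group. Then:
\begin{itemize}
\item the reduction modulo $\ell$ of an integral irreducible
$\overline{\mathbb Q}_\ell$-representation of $G$ has length at most $C(n)$
(Theorem~\ref{thm:reduction});
\item the parabolic induction of an irreducible
$\overline{\mathbb F}_\ell$-representation of a Levi subgroup has length at most
$C(n)$, and every Jacquet module of an irreducible
$\overline{\mathbb F}_\ell$-representation of $G$ has length at most $|W|\,C(n)$
(Theorem~\ref{thm:induction}).
\end{itemize}
We make no attempt to find the best constant.

Both statements come from one projective object $\CP$ of the category of smooth
$\overline{\mathbb Z}_\ell[G]$-modules, which satisfies
$$1\leq \dim\Hom_G(\CP,V)\leq C(n)$$
for every irreducible $V$ over $\overline{\mathbb Q}_\ell$ or
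$\overline{\mathbb F}_\ell$. It is compactly induced from projective envelopes of
simple modules of parahoric subgroups. One must choose enough simple modules for
the lower bound, and few enough for the upper one. We take those that lie over the
\emph{selected} representations of the pro-$p$ radicals. These were introduced by
J.-K.~Yu and J.~Yu~\cite{YY1,YY2} in their construction of complex types for
arbitrary $G$. (The existence of such types was also proved by Nie~\cite{Nie}.)

The argument has three steps. In section~\ref{sec:finite} we bound the length of
the reduction of an arbitrary irreducible representation of a parahoric subgroup,
using the tilting representations of Eteve and Zhu and the Larsen--Pink theorem.
After some preparation in section~\ref{sec:selected}, we prove in
section~\ref{sec:exhaustion} that selected representations occur in every nonzero
module over $\overline{\mathbb Z}_\ell$. This is not a formal consequence of the
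complex statement, and we use an Euler characteristic on the building to remove
the denominators. In section~\ref{sec:multiplicities} we show that, in
characteristic zero, the selected part of an induced representation has bounded
length under each parahoric subgroup. The last two sections combine these facts.

Two of our inputs are recent preprints. What we take from them is stated in
Theorems~\ref{thm:eteve} and~\ref{thm:YY}.

Throughout, we write $\CK=\overline{\mathbb Q}_\ell$,
$\OO=\overline{\mathbb Z}_\ell$ and $k=\overline{\mathbb F}_\ell$. We fix a square
root of $p$ in $\OO$ and an isomorphism of $\CK$ with $\mathbb C$. Representations
are smooth, and have coefficients in $\CK$ unless we say otherwise. We call a
quantity \emph{bounded} if it has an upper bound depending only on $n$. There are
finitely many root data of a given rank, so $|W|$ is bounded.

\section{Finite group theory}\label{sec:finite}

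For a representation $\xi$ of a finite group $\Gamma$, let $L(\xi)$ be the length
of its reduction modulo $\ell$. Let $L(\Gamma)$ be the maximum of $L(\xi)$ over
irreducible $\xi$. Then $L(\Gamma)$ is multiplicative on direct products and does
not increase on passing to a quotient. The restriction of an irreducible
representation to a subgroup $\Gamma'$ has length at most $[\Gamma:\Gamma']$, so
that
\begin{equation}\label{eq:index}
L(\Gamma)\leq[\Gamma:\Gamma']\,L(\Gamma').
\end{equation}

We start with groups of Lie type. Let $H$ be a connected reductive group over
$\Fpb$, with a Steinberg endomorphism $\Fr$ and an $\Fr$-stable Borel pair
$T\subset B$. Let $W_H$ be the Weyl group and $\nu$ the number of positive roots.
For $w\in W_H$ let $Y(w)$ be the Deligne--Lusztig variety with its action of
$H^{\Fr}\times T^{w\Fr}$, and let $R_w^\theta$ be the Deligne--Lusztig character
attached to $\theta:T^{w\Fr}\to\CK^\times$.

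In~\cite{Et1} Eteve studies a category of $k$-sheaves on a stack stratified by
$W_H$. For each $w\in W_H$ and each $\chi:T^{w\Fr}\to k^\times$ it has a standard
object $\Delta_{w,\chi}$. Its indecomposable tilting objects are the $T_{w,\chi}$,
where $T_{w,\chi}$ is characterized by being supported on the closure of the
stratum of $w$ and having $\Delta_{w,\chi}$ once in a standard filtration. There
is a triangulated functor $\ch$ from this category to the derived category of
$k[H^{\Fr}]$-modules.

\begin{theorem}[{\cite[\S\S1.2, 2.2, 2.3]{Et1}; for (2) see also~\cite{Zhu}}]
\label{thm:eteve}\leavevmode
\begin{enumerate}
\item Up to shift, $\ch(\Delta_{w,\chi})$ is the summand of $R\Gamma_c(Y(w),k)$
cut out by the block of $k[T^{w\Fr}]$ containing $\chi$.
\item The functor $\ch$ takes tilting objects to projective modules in degree
zero, and these modules generate the derived category.
\item Pushforward from the free monodromic Hecke category of $H$, suitably
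shifted, preserves tilting objects. It takes the standard object indexed by $w$
and a monodromy character $\chi$ to $\Delta_{w,\chi}$ if $\chi$ factors through
$T^{w\Fr}$.
\end{enumerate}
\end{theorem}

The remaining standard objects in (3) push forward to zero, since a local system
on a torus with nontrivial generalized monodromy has no cohomology.

\begin{proposition}\label{prop:lie}
We have $L(H^{\Fr})\leq 2^{\nu}|W_H|^3$.
\end{proposition}
\begin{proof}
We use the Bott--Samelson construction in the free monodromic category
(\cite{BY} for unipotent monodromy, and \cite{Go,Et2} in general). A convolution
of tilting objects is tilting. For each simple reflection $s$ and each monodromy
there is a tilting object, convolution with which takes a standard object indexed
by $y\in W_H$ to an object filtered by one standard object indexed by $ys$ and at
most one indexed by $y$. The monodromy characters stay in a single $W_H$-orbit.

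Apply this along a reduced expression for $w$ and push forward. For every pair
$(w,\chi)$ we obtain a tilting object that has $T_{w,\chi}$ as a summand and is
filtered by at most $2^\nu$ objects $\Delta_{y,\chi'}$, all with
$\chi'\in W_H\chi$. Let $Q$ be the image under $\ch$ of the direct sum of these
objects. By Theorem~\ref{thm:eteve}(2), $Q$ is projective and maps onto every
simple module. If $\Psi$ is the character of the lift of $Q$ to $\OO$, Brauer
reciprocity gives $L(\xi)\leq\langle\Psi,\xi\rangle$ for all irreducible $\xi$.

A given $\Delta_{y,\chi'}$ arises from at most $|W_H|^2$ pairs $(w,\chi)$. Hence,
by Theorem~\ref{thm:eteve}(1), $\Psi$ is a combination of the $R_y^\theta$ with
coefficients of absolute value at most $2^\nu|W_H|^2$. On the other hand,
$|W_H|^{-1}\sum_{y,\theta}\langle\xi,R_y^\theta\rangle R_y^\theta$ is the
orthogonal projection of $\xi$ onto the uniform functions~\cite[12.12]{DM}. So
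$\sum_{y,\theta}\langle\xi,R_y^\theta\rangle^2\leq|W_H|$. These inner products are
integers, so the sum of their absolute values is also at most $|W_H|$.
\end{proof}

In positive depth, Clifford theory leads to subgroups of finite reductive groups
over which we have no control, and to their central extensions. We therefore need
a statement about all linear groups.

\begin{proposition}\label{prop:linear}
For every $m$ there is a constant $c(m)$, independent of $p$ and $\ell$, such that
$L(\Gamma)\leq c(m)$ whenever $\Gamma$ is a finite group whose quotient by some
normal $p$-subgroup embeds in $\GL_m(\Fpb)$.
\end{proposition}
\begin{proof}
The hypothesis passes to subgroups. Let $N$ be the largest normal $p$-subgroup of
$\Gamma$. Semisimplifying the given representation, we see that
$\overline\Gamma=\Gamma/N$ embeds in $\GL_m(\Fpb)$. Let $\xi$ be an irreducible
representation of $\Gamma$ and let $\theta$ be a constituent of $\xi|_N$.
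Induction from the stabilizer of $\theta$ is an equivalence on modules lying over
$\theta$, both over $\CK$ and over $k$. By induction on $|\Gamma|$ we may thus
assume that $\Gamma$ stabilizes $\theta$.

A lattice in $\theta$ then extends to a projective representation
$\widetilde\theta$ of $\Gamma$ over $\OO$. Since $\dim\theta$ is a power of $p$,
we can normalize determinants so that its cocycle takes values in the $p$-power
roots of unity. Thus $\xi=\widetilde\theta\otimes\xi'$, where $\xi'$ is an
irreducible representation of a central extension $\widetilde\Gamma$ of
$\overline\Gamma$ by a cyclic $p$-group $Z$. The reduction of $\theta$ is
irreducible, so $L(\xi)=L(\xi')$. It remains to bound $L(\widetilde\Gamma)$.

The group $\overline\Gamma$ has no nontrivial normal $p$-subgroup. By
\cite[Theorem 0.2]{LP} it therefore has normal subgroups
$\Gamma_2\subset\Gamma_1$ such that $[\overline\Gamma:\Gamma_1]$ is bounded in
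terms of $m$, the group $\Gamma_2$ is abelian of order prime to $p$, and
$\Gamma_1/\Gamma_2$ is a product of simple groups $S_1,\dots,S_r$ of Lie type in
characteristic $p$. As $\overline\Gamma$ permutes the weights of $\Gamma_2$, the
centralizer of $\Gamma_2$ has index at most $m!$. Shrinking $\Gamma_1$, we may
assume that $\Gamma_2$ is central in it.

Now $\Gamma_1$ is a central product of $\Gamma_2$ and perfect central extensions
of the $S_i$. Each of the latter acts nontrivially on some composition factor of
$\Fpb^{\,m}$, and contributes a tensor factor of dimension at least two to it.
Hence $r\leq m$, and each $S_i$ has a nontrivial projective representation of
dimension at most $m$ over $\Fpb$. This bounds the rank of $S_i$ in terms of
$m$~\cite[5.4.13]{KL}.

Let $\widetilde\Gamma_1$ be the preimage of $\Gamma_1$ in $\widetilde\Gamma$. The
preimage of $\Gamma_2$ splits uniquely as $Z\times\Gamma_2$, and so is central in
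$\widetilde\Gamma_1$. Thus $\widetilde\Gamma_1$ is a quotient of the product of an
abelian group with the universal covers of the $S_i$. Apart from finitely many
groups in all, such a cover is $H^{\Fr}$ for a simple, simply connected $H$ of the
corresponding type~\cite[\S24.2]{MT}. We conclude by Proposition~\ref{prop:lie}
and~\eqref{eq:index}.
\end{proof}

\begin{corollary}\label{cor:parahoric}
There is a constant $c_1(n)$ such that $L(\xi)\leq c_1(n)$ for every irreducible
representation $\xi$ of a parahoric subgroup of $G$.
\end{corollary}
\begin{proof}
The representation $\xi$ factors through a finite quotient. Modulo its pro-$p$
radical, the parahoric subgroup is the group of rational points of a connected
reductive group of rank at most $n$ over a finite field. Such a group embeds in
$\GL_m(\Fpb)$ with $m$ bounded.
\end{proof}

\section{Selected representations}\label{sec:selected}

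Let $\CB$ be the reduced building of $G$. For $x\in\CB$ let $G_{x,t}$ be the
Moy--Prasad filtration, $K_x=G_{x,0}$ the parahoric subgroup, and $N_x=G_{x,0+}$
its pro-$p$ radical. Let $A$ be an apartment containing $x$, with maximal split
torus $S$. A vector $v\in X_*(S)\otimes\mathbb R$ determines a parabolic subgroup
$P_v=M_vU_v$, where the roots of $U_v$ are those positive on $v$. When $v$ is
understood we write
$$P=MU,\qquad \bU=U_{-v},\qquad U_{x,t}=U\cap G_{x,t},\qquad
\bU_{x,t}=\bU\cap G_{x,t}.$$
All points of the line $x+\mathbb Rv$ have the same image in the reduced building
of $M$, and we denote this image by $x$ as well. We use the following standard
facts~\cite{KP}.
\begin{enumerate}
\item[(B1)] The group $U_{x,t}$ is generated by the affine root groups
$U_\psi\subset U$ with $\psi(x)\geq t$. It equals $N_x\cap U$ for small $t>0$. If
$y=x+v$, there is a $\delta>0$ such that $U_{x,t}\subset U_{y,t+\delta}$ and
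$\bU_{y,t}\subset\bU_{x,t+\delta}$ for all $t\geq0$. In particular
$K_x\cap U\subset N_y$ and $K_y\cap\bU\subset N_x$.
\item[(B2)] We have $N_x=(N_x\cap\bU)(N_x\cap M)(N_x\cap U)$ and
$K_x\cap P=(K_x\cap M)(K_x\cap U)$. The groups $K_x\cap M$ and $N_x\cap M$ are the
parahoric subgroup of $M$ at $x$ and its pro-$p$ radical.
\item[(B3)] If $z=x+\epsilon v$ with $\epsilon>0$ small, then
$$N_z=N_x(K_x\cap U),\qquad
K_z=N_x(K_x\cap P)=(N_x\cap\bU)(K_x\cap M)(K_x\cap U).$$
Both groups meet $U$ in $K_x\cap U$, and $\bU$ in $N_x\cap\bU$.
\item[(B4)] The group $K_x$ is transitive on the apartments containing $x$.
\end{enumerate}

\begin{definition}[{\cite[\S1.2]{YY2}}]\label{def:selected}
An irreducible representation $\tau$ of $N_x$ is \emph{selected at $x$} if the
following holds for every apartment containing $x$, every $v$, and every $t>0$: if
$\tau$ has nonzero $U_{x,t}$-fixed vectors, then some conjugate of $\tau$ under
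$K_x\cap U$ has nonzero $\bU_{x,t}$-fixed vectors.
\end{definition}

\begin{remark}
In~\cite{YY2} the condition is that every direction at $x$ for which $\tau$ has
such fixed vectors at level $t$ has an opposite direction with the same property.
The two formulations agree. Indeed, by (B4) the directions opposite to $v$ are the
translates of $-v$ under $K_{x+\epsilon v}=(K_x\cap U)(K_x\cap M)N_x$, and the
last two factors fix the direction $-v$.
\end{remark}

The notion is invariant under conjugation by $G$. Since $N_x$ is a pro-$p$ group,
the central idempotents of its irreducible representations have coefficients in
$\OO$. On any smooth $\OO[N_x]$-module we thus have a projector $e_x$ onto the sum
of the selected isotypic components. On a $K_x$-module it commutes with $K_x$, and
on a $G$-module we have $ge_xg^{-1}=e_{gx}$. We write $e_x^M$ for the analogous
projector for $M$.

In the language of~\cite{YY2}, the space $e_xV$ is the costalk at $x$ of the
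terminal (that is, level zero) cosheaf of $V$; see \cite[Theorem 2.7.1]{YY1} and
\cite[\S1.2]{YY2}. We need two results about it, both in characteristic zero.

\begin{theorem}[Yu--Yu]\label{thm:YY}\leavevmode
\begin{enumerate}
\item \textup{(\cite[Theorems D and A.2.1]{YY2})} Let $V$ be a smooth
representation of $G$, and let $j:V\to V_U$ be the projection to its Jacquet
module. Then $j(e_xV)=e_x^M(V_U)$ for all $x\in A$.
\item \textup{(\cite[Theorem 1.1.2]{YY1}, \cite[Theorem D]{YY2})} Let $\rho$ be an
irreducible supercuspidal representation of $G$. The points $x\in\CB$ with
$e_x\rho\neq0$ form a single $G$-orbit. For such an $x$, the space $e_x\rho$ is an
irreducible representation of the stabilizer of $x$, and $\rho$ is compactly
induced from it.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:char0}
Every smooth $\CK[G]$-module $V$ is the sum of the spaces $e_xV$.
\end{corollary}
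\begin{proof}
An irreducible representation has a Jacquet module with a supercuspidal quotient,
so by the theorem it is not killed by every $e_x$. Hence the $G$-module
$V/\sum_xe_xV$ has no irreducible subquotient.
\end{proof}

In the rest of this section we describe how selected representations behave along
a line. Several of the statements have close counterparts in~\cite[\S2]{YY2}. We
derive all of them from Theorem~\ref{thm:YY}. The first lemma is well known;
compare~\cite{Dat,CMO}.

\begin{lemma}\label{lem:pure}
Let $Q$ be a compact open subgroup with $Q=(Q\cap\bU)(Q\cap M)(Q\cap U)$. Call an
irreducible representation $\lambda$ of $Q$ \emph{pure} if $\lambda^{Q\cap U}$ and
$\lambda^{Q\cap\bU}$ are both nonzero. In this case these two representations of
$Q\cap M$ are irreducible and isomorphic. Every irreducible representation of
$Q\cap M$ arises in this way from exactly one pure $\lambda$, its \emph{pure
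lift}.
\end{lemma}
\begin{proof}
Let $\sigma,\sigma'$ be irreducible representations of $Q\cap M$. The group $Q$ is
the product of $Q\cap M\bU$ and $Q\cap MU$, and these intersect in $Q\cap M$. The
Mackey formula and Frobenius reciprocity give
$$\sum_\lambda[\lambda^{Q\cap U}:\sigma]\,[\lambda^{Q\cap\bU}:\sigma']
=\dim\Hom_Q(\Ind_{Q\cap MU}^Q\sigma,\Ind_{Q\cap M\bU}^Q\sigma')
=\dim\Hom_{Q\cap M}(\sigma,\sigma').$$
All the assertions follow.
\end{proof}

We write $\lambda_x(\sigma)$ for the pure lift to $N_x$ of an irreducible
representation $\sigma$ of $N_x\cap M$.

\begin{lemma}\label{lem:levi}\leavevmode
\begin{enumerate}
\item If $\tau$ is selected at $x$ and $\sigma=\tau^{N_x\cap U}$ is nonzero, then
$\sigma$ is irreducible and $\tau$ is conjugate to $\lambda_x(\sigma)$ under
$K_x\cap U$.
\item The representation $\lambda_x(\sigma)$ is selected at $x$ if, and only if,
$\sigma$ is selected at $x$ for the group $M$.
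\end{enumerate}
\end{lemma}
\begin{proof}
Conjugation by $K_x\cap U$ preserves $N_x\cap U$ and acts trivially on
$(N_x\cap P)/(N_x\cap U)$, so it does not change the isomorphism class of
$\tau^{N_x\cap U}$. By Definition~\ref{def:selected} with $t$ small, some
conjugate of $\tau$ is pure. This proves (1).

For (2), put $\lambda=\lambda_x(\sigma)$ and $V=\cInd_{N_x}^G\lambda$. As a
$P$-module, $V$ has the direct summand $\cInd_{N_x\cap P}^P\lambda$, whose
$U$-coinvariants are $\cInd_{N_x\cap M}^M\sigma$. So $j$ maps the subspace
$\lambda$ of $V$ onto a copy of $\sigma$. If $\lambda$ is selected, then so is
$\sigma$, by Theorem~\ref{thm:YY}(1). If $\sigma$ is selected, the same theorem
shows that $\sigma$ occurs in $j(e_xV)$, and hence in $\tau^{N_x\cap U}$ for some
selected $\tau$. By (1), $\lambda$ is conjugate to $\tau$.
\end{proof}

\begin{lemma}\label{lem:move}
Let $z=x+\epsilon v$ be as in \textup{(B3)}, and let $\tau$ be an irreducible
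representation of $N_z$ with nonzero $(N_z\cap U)$-fixed vectors. The following
are equivalent:
\begin{enumerate}
\item $\tau$ is selected at $z$;
\item the constituents of $\tau|_{N_x}$ are selected at $x$;
\item $\tau=\lambda_z(\sigma)$ for some $\sigma$ that is selected at $x$ for $M$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $K_z\cap U\subset N_z$, the equivalence of (1) and (3) is
Lemma~\ref{lem:levi} at $z$. Note also that $N_x\subset N_z\subset K_x$, so the
constituents of $\tau|_{N_x}$ form one $N_z$-orbit, and either all or none of them
are selected.

Assume (3). Since $N_z=N_x(N_z\cap U)$, the subspace $\sigma=\tau^{N_z\cap U}$
generates $\tau$ over $N_x$. Thus every constituent of $\tau|_{N_x}$ contains
$\sigma$ in its $(N_x\cap U)$-fixed vectors. Some constituent has vectors fixed by
$N_x\cap\bU=N_z\cap\bU$. That one is $\lambda_x(\sigma)$, which is selected.

Assume (2). Some constituent has $(N_x\cap U)$-fixed vectors. By
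Lemma~\ref{lem:levi}, one of its conjugates under $K_x\cap U\subset N_z$ is
$\lambda_x(\sigma)$ with $\sigma$ selected. This conjugate also occurs in $\tau$.
So $\tau^{N_z\cap\bU}$ contains $\sigma$, and $\tau=\lambda_z(\sigma)$.
\end{proof}

Now let $y=x+v$ be distinct from $x$. We say that irreducible representations
$\tau$ of $N_x$ and $\tau'$ of $N_y$ \emph{intertwine} if
$\Hom_{N_x\cap N_y}(\tau,\tau')\neq0$. This relation is symmetric. By (B1) it is
preserved if we conjugate $\tau$ by $K_x\cap U$, or $\tau'$ by $K_y\cap\bU$.

\begin{lemma}\label{lem:transfer}
Suppose that $\tau$ and $\tau'$ intertwine, and that $\tau$ has nonzero vectors
fixed by $\bU_{x,t}$, where $t>0$. Then $\tau'$ has nonzero vectors fixed by
$\bU_{x,t}\cap N_y$.
\end{lemma}
\begin{proof}
The space $\tau^{\bU_{x,t}}$ is stable under $N_x\cap\bU$. By (B2) it therefore
generates $\tau$ over $N_x\cap P$, which is contained in $N_x\cap N_y$. So a
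nonzero intertwining map cannot vanish on it.
\end{proof}

\begin{proposition}\label{prop:intertwine}
Suppose that $\tau$ is selected at $x$, that $\tau'$ is selected at $y$, and that
they intertwine. Then $\tau^{N_x\cap U}$ and $(\tau')^{N_y\cap\bU}$ are nonzero.
\end{proposition}
\begin{proof}
Let $I$ be the set of $t>0$ with $\tau^{U_{x,t}}\neq0$, and $I'$ the set of $t>0$
with $(\tau')^{\bU_{y,t}}\neq0$. Both contain all large $t$. Let $t\in I$. Some
conjugate of $\tau$ under $K_x\cap U$ has $\bU_{x,t}$-fixed vectors, and it still
intertwines with $\tau'$. By Lemma~\ref{lem:transfer} and (B1), $I'$ contains
every positive $t'\geq t-\delta$. The same holds with $I$ and $I'$ exchanged.
Repeating the argument, we find that $I=I'=(0,\infty)$.
\end{proof}

\section{Exhaustion with integral coefficients}\label{sec:exhaustion}

The aim of this section is to prove Corollary~\ref{cor:char0} over $\OO$. We first
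establish an identity between the projectors.

\begin{lemma}\label{lem:segment}
Let $x\neq y$ be points of $\CB$, and let $z$ be a point of the open segment
$(x,y)$ sufficiently close to $x$. Then $e_xe_y=e_ze_y$ on every smooth
$\CK[G]$-module.
\end{lemma}
\begin{proof}
Work in an apartment containing $x$ and $y$, with $y=x+v$. On the isotypic
component of an irreducible representation $\tau$ of $N_z$, each of $e_x$ and
$e_z$ acts by $0$ or $1$. The image of $e_y$ projects to zero in this component
unless $\tau$ intertwines with some $\tau'$ selected at $y$. For such a $\tau$ we
must therefore show that conditions (1) and (2) of Lemma~\ref{lem:move} are
equivalent. By that lemma, it suffices to show that each of them implies
$\tau^{N_z\cap U}\neq0$.

For (1) this is Proposition~\ref{prop:intertwine}, applied to $z$ and $y$. Assume
(2). Some constituent of $\tau|_{N_x}$ intertwines with $\tau'$, so
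$(\tau')^{N_y\cap\bU}\neq0$ by the same proposition. As $\tau'$ is selected, one
of its conjugates under $K_y\cap\bU$ has $(N_y\cap U)$-fixed vectors. This
conjugate still intertwines with $\tau$. Lemma~\ref{lem:transfer}, applied from
$y$ to $z$, now gives $\tau^{N_z\cap U}\neq0$.
\end{proof}

To have only finitely many projectors on a bounded set, we truncate. For $r>0$ let
$\varepsilon_x$ be the projector onto $G_{x,r+}$-fixed vectors, and put
$e_x^r=e_x\varepsilon_x=\varepsilon_xe_x$. For $z$ close to $x$ on $(x,y)$ we have
$G_{z,r+}=G_{x,r+}U_{x,r}$ and $U_{x,r}\subset G_{y,r+}$. Hence
$\varepsilon_x\varepsilon_y=\varepsilon_z\varepsilon_y$. Moreover $\varepsilon_z$
commutes with $e_x$, because $G_{z,r+}\subset K_x$. The lemma thus gives
\begin{equation}\label{eq:segment}
e_x^re_y^r=\varepsilon_ze_xe_y\varepsilon_y
=\varepsilon_ze_ze_y\varepsilon_y=e_z^re_y^r.
\end{equation}

Each facet is a finite disjoint union of relatively open convex polytopes on which
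$e_x^r$ is constant. To see this, fix an apartment $A$ containing the facet. The
groups $K_x$ and $N_x$ are constant on the facet. By (B4), it is enough to test
Definition~\ref{def:selected} in $A$, for all $K_x$-conjugates of $\tau$. If
$\tau$ is trivial on $G_{x,r+}$, only the levels $t\leq r$ matter. So by (B1),
$e_x^r$ depends only on which affine roots $\psi$ satisfy $0<\psi(x)\leq r$, and
on the order relations among their values. Finitely many affine roots are
involved.

Let $\Omega\subset\CB$ be a compact convex union of facets. Partition it into
finitely many polytopes $\omega$ as above, write $e_\omega^r$ for the value of
$e_x^r$ on $\omega$, and set
$$E_\Omega=\sum_\omega(-1)^{\dim\omega}e_\omega^r.$$
Alternating sums of this kind, taken over facets, were used by Meyer and
Solleveld~\cite{MS} and by Bezrukavnikov, Kazhdan and Varshavsky~\cite{BKV}. Our
projectors are not constant on facets, so we give a direct argument.

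\begin{proposition}\label{prop:euler}
For all $y\in\Omega$ we have $E_\Omega e_y^r=e_y^r$ on every smooth
$\CK[G]$-module.
\end{proposition}
\begin{proof}
Let $\chi_c$ be the Euler characteristic with compact supports. It is additive on
semialgebraic subsets of the finite complex $\Omega$, and
$\chi_c(\omega)=(-1)^{\dim\omega}$. Thus $E_\Omega e_y^r$ is the integral over
$\Omega$, with respect to $\chi_c$, of the function $x\mapsto e_x^re_y^r$. We
compute this integral with another partition.

Let $\omega'$ be the set of $x\in\Omega\setminus\{y\}$ such that all points of
$(x,y)$ sufficiently close to $x$ lie in $\omega$. The segment $[x,y]$ lies in
$\Omega$ and meets each $\omega$ in a convex set, so the sets $\omega'$ partition
$\Omega\setminus\{y\}$. By~\eqref{eq:segment}, our function takes the constant
value $e_\omega^re_y^r$ on $\omega'$.

The set $\omega'$ is a semialgebraic subset of the closure of $\omega$, and so
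lies in an apartment containing $y$. An open ray from $y$ in this apartment meets
$\omega$ either in at most one point or in a bounded open interval $(a,b)$. It
misses $\omega'$ in the first case, and meets it in $(a,b]$ in the second. A
half-open interval has $\chi_c=0$. Projecting to the sphere of directions at $y$,
we conclude that $\chi_c(\omega')=0$. Only the point $y$ contributes to the
integral, and it contributes $e_y^r$.
\end{proof}

\begin{theorem}\label{thm:exhaustion}
Every smooth $\OO[G]$-module $V$ is the sum of the submodules $e_xV$.
\end{theorem}
\begin{proof}
Let $Q$ be an open pro-$p$ subgroup, and let $f\in C_c^\infty(G,\OO)$ be its
characteristic function. By Corollary~\ref{cor:char0} we can write
$f=\sum_ie_{y_i}f_i$ with finitely many $f_i\in C_c^\infty(G,\CK)$. For $r$ large
we then have $f=\sum_ie_{y_i}^rf_i$.

Let $\Omega$ be the fixed locus in $\CB$ of the open subgroup
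$\bigcap_iN_{y_i}$. It is a closed convex union of facets containing the $y_i$. It
is also compact, since otherwise it would contain a ray, and an open subgroup
would lie in a proper parabolic subgroup. Proposition~\ref{prop:euler} gives
$$f=E_\Omega f=\sum_\omega(-1)^{\dim\omega}e_\omega^rf.$$
The $f_i$ no longer appear, and this is an identity in $C_c^\infty(G,\OO)$. Any
vector $a\in V^Q$ is the image of $f$ under a $G$-map $C_c^\infty(G,\OO)\to V$.
Hence $a=\sum_\omega(-1)^{\dim\omega}e_\omega^ra$.
\end{proof}

\section{Multiplicities in characteristic zero}\label{sec:multiplicities}

For a facet $\ff$ of $\CB$, with parahoric subgroup $K_\ff$, and a smooth
$\OO[K_\ff]$-module $V$, put
$$V[\ff]=\sum_{x\in\ff}e_xV.$$
This is a $K_\ff$-stable sum of isotypic components for the pro-$p$ radical of
$K_\ff$. In this section we bound its length when $V$ is parabolically induced
from an irreducible supercuspidal representation $\rho$ of a Levi subgroup $M$.

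Choose an apartment $A$ and a vector $v$ such that the inducing parabolic subgroup
is $P=P_v=MU$. Let $\ff$ be a facet in $A$, put $K=K_\ff$, and let $N$ be the
pro-$p$ radical of $K$.

\begin{lemma}\label{lem:count}
There is a constant $c_2(n)$ such that $\sum_{x\in\ff}e_x^M\rho$ has length at
most $c_2(n)$ as a representation of $K\cap M$.
\end{lemma}
\begin{proof}
The image of $\ff$ in the reduced building of $M$ lies in a single facet. Let
$M_\ff$ be the stabilizer in $M$ of that facet, and let $A_M$ be the maximal split
central torus of $M$. Then $A_M(K\cap M)$ is a normal subgroup of finite index $d$
in $M_\ff$.

We claim that $d$ is bounded. The kernel of the Kottwitz map
$M_\ff\to\pi_1(M)_I$ is $K\cap M$, where $I$ is the inertia group
(see~\cite{HR,KP}). So $d$ is at most the order of the torsion subgroup of
$\pi_1(M)_I/X_*(A_M)$. This group is determined by the root datum of $M$, together
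with the images of the Galois and inertia groups in its automorphism group. As
$\GL_n(\mathbb Z)$ has finitely many conjugacy classes of finite subgroups, there
are finitely many possibilities for these data. This proves the claim.

Suppose that $e_x^M\rho\neq0$ for some $x\in\ff$, and let $M_x\subset M_\ff$ be
the stabilizer of $x$ in $M$. By Theorem~\ref{thm:YY}(2), the sum in question is a
sum of at most $[M_\ff:M_x]$ translates of the irreducible $M_x$-module
$e_x^M\rho$. Since $A_M$ acts by scalars, each translate has length at most
$[M_x:A_M(K\cap M)]$ over $K\cap M$. The total length is at most $d$.
\end{proof}

Put $J=N(K\cap P)$. By (B3), $J=K_{x+\epsilon v}$ for every $x\in\ff$ and all
small $\epsilon>0$, and Lemma~\ref{lem:pure} applies to $J$. Let $\eta$ be an
irreducible representation of $K\cap M$ and let $\Lambda$ be its pure lift to $J$.
It occurs exactly once in $\Ind_{K\cap P}^J\eta$, so we may regard
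$\Ind_J^K\Lambda$ as a subspace of $\Ind_{K\cap P}^K\eta$.

\begin{lemma}\label{lem:part}
Suppose that $x\in\ff$ and that $e_x\Ind_{K\cap P}^K\eta$ is nonzero. Then this
space equals $\Ind_J^K\Lambda$. Moreover $e_x^M\eta=\eta$, and
$e_{x+\epsilon v}\Lambda=\Lambda$ for all small $\epsilon>0$.
\end{lemma}
\begin{proof}
The set of representations selected at $x$ is stable under $K$, so $e_x$ commutes
with $\Ind_J^K$. Let $\Lambda_1$ be an irreducible constituent of
$e_x\Ind_{K\cap P}^J\eta$, and put $z=x+\epsilon v$. By Frobenius reciprocity,
$\Lambda_1^{K\cap U}$ contains $\eta$. Hence some irreducible $N_z$-constituent
$\tau$ of $\Lambda_1$ has vectors fixed by $K\cap U=N_z\cap U$.

By Lemma~\ref{lem:move}, $\tau$ is selected at $z$ and equals $\lambda_z(\sigma)$
with $\sigma$ selected. In particular $\Lambda_1$ has vectors fixed by
$N_z\cap\bU=J\cap\bU$. So $\Lambda_1$ is pure, and $\Lambda_1=\Lambda$. Finally,
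$\eta=\Lambda^{K\cap U}$ contains $\sigma$, and $\Lambda$ contains $\tau$. The
last two assertions follow because $\eta$ and $\Lambda$ are irreducible.
\end{proof}

The next step is a bound of Harish-Chandra type. Its proof uses the freedom in the
choice of $\epsilon$.

\begin{lemma}\label{lem:mackey}
In the situation of Lemma~\ref{lem:part}, suppose that $\eta$ occurs in $\rho$.
Then $\Ind_J^K\Lambda$ has length at most $|W|$.
\end{lemma}
\begin{proof}
We may assume $P\neq G$. We first show that
\begin{equation}\label{eq:cusp}
\eta^{K\cap M\cap U_{v'}}=0\quad\text{whenever $v'$ is not central in $M$.}
\end{equation}
Otherwise Lemma~\ref{lem:move}, applied to $M$ and $v'$, would give
$e^M_{x+\epsilon v'}\rho\neq0$ for all small $\epsilon>0$. An $M$-orbit meets a
facet in a finite set, so this contradicts Theorem~\ref{thm:YY}(2).

By the Bruhat decomposition of $K/N$, there are at most $|W|$ double cosets in
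$J\backslash K/J$, and they have representatives $w$ that normalize $S$. Fix such
a $w$. Put $J'=wJw^{-1}$, and let $\Lambda'$ be the conjugate of $\Lambda$ by $w$.
By the Mackey formula it suffices to show that
$\dim\Hom_{J\cap J'}(\Lambda',\Lambda)\leq1$.

Choose $0<\epsilon'\ll\epsilon\ll1$ and put
$$z=x+\epsilon v,\qquad z'=x+\epsilon'wv,\qquad
c=\epsilon'wv-\epsilon v.$$
Then $J=K_z$, $J'=K_{z'}$ and $z'=z+c$. By Lemma~\ref{lem:part} we have
$e_z\Lambda=\Lambda$ and $e_{z'}\Lambda'=\Lambda'$. Since $\epsilon'$ is much
smaller than $\epsilon$,
$$U_c=\bU\,(M\cap U_{wv}).$$
By (B1) we have $J\cap U_c\subset N_{z'}$ and $J'\cap U_{-c}\subset N_z$.

Let $\phi:\Lambda'\to\Lambda$ be a nonzero $(J\cap J')$-map. It is nonzero on some
irreducible $N_{z'}$-submodule $\tau'$, which thus intertwines with a
representation selected at $z$. By Proposition~\ref{prop:intertwine}, $\tau'$ has
vectors fixed by $N_{z'}\cap U_{-c}$. As $\tau'$ is selected, we may translate it
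by an element of $J'\cap U_{-c}\subset J\cap J'$ so that it also has vectors fixed
by $N_{z'}\cap U_c$. The latter vectors generate $\tau'$ over
$N_{z'}\cap U_{-c}$, so $\phi$ is nonzero on one of them. It follows that
$\Lambda^{J\cap U_c}\neq0$.

Now $\Lambda^{J\cap\bU}$ is isomorphic to $\eta$, so $\eta$ has nonzero vectors
fixed by $K\cap M\cap U_{wv}$. By~\eqref{eq:cusp}, $wv$ is central in $M$. Thus
$M\subset wMw^{-1}$, so the two are equal, and $U_c=\bU$ and $U_{-c}=U$. By (B2)
and (B3),
$$J'=N_{z'}(K\cap M)=(N_{z'}\cap\bU)(K\cap M)(N_{z'}\cap U).$$
We saw above that $\Lambda'$ is pure for this decomposition. Hence
$(\Lambda')^{J'\cap U}$ is an irreducible representation of $K\cap M$.

Finally, $\Lambda$ is generated by $\Lambda^{K\cap U}\cong\eta$ over
$J\cap\bU=N\cap\bU$, which lies in $J\cap J'$. As $J'\cap U\subset K\cap U$,
restriction gives an injection
$$\Hom_{J\cap J'}(\Lambda,\Lambda')\hookrightarrow
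\Hom_{K\cap M}\bigl(\eta,(\Lambda')^{J'\cap U}\bigr).$$
The target has dimension at most one. By semisimplicity, the source has the same
dimension as $\Hom_{J\cap J'}(\Lambda',\Lambda)$.
\end{proof}

\begin{theorem}\label{thm:multiplicity}
Let $V$ be parabolically induced from an irreducible $\CK$-representation of a
Levi subgroup of $G$, possibly $G$ itself. Then for every facet $\ff$, the
$K_\ff$-module $V[\ff]$ has length at most $|W|^2c_2(n)$.
\end{theorem}
\begin{proof}
We can embed $V$ in some $i_P^G\rho$ with $\rho$ irreducible and supercuspidal, so
we may assume that $V=i_P^G\rho$. After conjugating we may also assume that
$\ff\subset A$. By the Iwasawa decomposition, $P\backslash G/K_\ff$ has at most
$|W|$ elements, with representatives $g$ that normalize $S$. The corresponding
summands of $V|_{K_\ff}$ are conjugate to
$\Ind_{K_{g\ff}\cap P}^{K_{g\ff}}\rho$. It thus suffices to show, for every facet
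$\ff$ in $A$, that $(\Ind_{K\cap P}^K\rho)[\ff]$ has length at most $|W|c_2(n)$.

Decompose $\rho|_{K\cap M}$ into irreducible summands $\eta$. By
Lemma~\ref{lem:part}, the space $(\Ind_{K\cap P}^K\eta)[\ff]$ is either zero or
$\Ind_J^K\Lambda$, and in the second case $\eta\subset e_x^M\rho$ for some
$x\in\ff$. By Lemma~\ref{lem:count} this happens for at most $c_2(n)$ summands. By
Lemma~\ref{lem:mackey}, each of them contributes at most $|W|$.
\end{proof}

\section{Construction of a projective generator}\label{sec:generator}

Fix a chamber of $\CB$. Its closure is a product of simplices whose dimensions sum
to at most $n$, so it contains at most $3^n$ facets. For each such facet $\ff$,
let $\Sigma_\ff$ be the set of isomorphism classes of simple smooth
$k[K_\ff]$-modules $\varphi$ with $\varphi[\ff]=\varphi$. Such a $\varphi$ is
trivial on an open normal pro-$p$ subgroup. Let $\CP_\varphi$ be the lift to $\OO$
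of its projective envelope over the resulting finite quotient. This is projective
as a smooth $\OO[K_\ff]$-module. We set
$$\CP=\bigoplus_{\ff}\ \bigoplus_{\varphi\in\Sigma_\ff}
\cInd_{K_\ff}^G\CP_\varphi.$$
For $\GL_n$, projectives compactly induced from the projective envelopes of
cuspidal types were used by Helm~\cite[\S4]{He}.

By Frobenius reciprocity $\CP$ is projective. For a representation $V$ over $k$,
\begin{equation}\label{eq:modular}
\dim_k\Hom_G(\CP,V)=\sum_\ff\operatorname{length}_{K_\ff}V[\ff].
\end{equation}
For a representation $V$ over $\CK$, Brauer reciprocity gives
\begin{equation}\label{eq:ordinary}
\dim_\CK\Hom_G(\CP,V)=\sum_\ff L(V[\ff]).
\end{equation}
Let $w(n)$ be the largest order of a Weyl group of rank at most $n$, and put
$$C(n)=3^n\,w(n)^2\,c_1(n)\,c_2(n).$$

\begin{theorem}\label{thm:generator}\leavevmode
\begin{enumerate}
\item We have $\Hom_G(\CP,V)\neq0$ for every nonzero smooth $\OO[G]$-module $V$.
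\item If $V$ is parabolically induced from an irreducible $\CK$-representation of
a Levi subgroup, possibly $G$ itself, then $\dim_\CK\Hom_G(\CP,V)\leq C(n)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Every point of $\CB$ has a conjugate in the closure of our chamber. So by
Theorem~\ref{thm:exhaustion}, $V[\ff]\neq0$ for one of our facets $\ff$. A nonzero
vector of $V[\ff]$ generates a quotient of $\OO[K_\ff/Q][\ff]$ for some open
normal pro-$p$ subgroup $Q$ of $K_\ff$. This module is a direct sum of modules
$\CP_\varphi$ with $\varphi\in\Sigma_\ff$, which proves (1).

Part (2) follows from~\eqref{eq:ordinary}, Theorem~\ref{thm:multiplicity} and
Corollary~\ref{cor:parahoric}.
\end{proof}

Recall that an admissible $\CK$-representation $V$ is \emph{integral} if it
contains a $G$-stable $\OO$-submodule $\CL$ such that $\CL^Q$ is a lattice in
$V^Q$ for every open pro-$p$ subgroup $Q$. We call $\CL\otimes_\OO k$ a reduction
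of $V$.

\begin{theorem}\label{thm:reduction}
Let $V$ be an integral irreducible $\CK$-representation of $G$. Then every
reduction $\overline V$ of $V$ satisfies
$$\operatorname{length}\overline V\leq\dim_k\Hom_G(\CP,\overline V)\leq C(n).$$
The same holds if $V$ is parabolically induced from an integral irreducible
representation of a Levi subgroup.
\end{theorem}
\begin{proof}
The functor $\Hom_G(\CP,-)$ is exact and, by Theorem~\ref{thm:generator}(1), kills
no nonzero module. This gives the first inequality. For each $\ff$, the module
$\CL[\ff]$ is a $K_\ff$-stable lattice in the finite-dimensional space $V[\ff]$,
and its reduction is $\overline V[\ff]$. So the right side of~\eqref{eq:modular}
for $\overline V$ equals the right side of~\eqref{eq:ordinary} for $V$. Now apply
Theorem~\ref{thm:generator}(2).
\end{proof}

\section{Parabolic induction and restriction}\label{sec:induction}

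To pass to arbitrary irreducible representations over $k$, we need to know that
they all appear in reductions. This is known~\cite{DHKM2}, and we recall how it
follows from the finiteness theorem of Dat, Helm, Kurinczuk and
Moss~\cite[Theorem 1.2]{DHKM}. That theorem concerns a noetherian
$\mathbb Z_\ell$-algebra $R$ and a finitely generated smooth $R[G]$-module $X$. It
asserts that the image $Z$ of the Bernstein center in the endomorphism ring of $X$
is a finitely generated $R$-algebra, and that $X$ is admissible over $Z$.

\begin{lemma}\label{lem:lift}
Every irreducible $k$-representation $\overline\pi$ of $G$ is a subquotient of a
reduction of an integral irreducible $\CK$-representation.
\end{lemma}
\begin{proof}
Choose an open pro-$p$ subgroup $Q$ with $\overline\pi^Q\neq0$. Let $R\subset\OO$
be the ring of integers of a finite extension of $\mathbb Q_\ell$, put
$X=\cInd_Q^GR$, and let $\mathcal H$ be the Hecke algebra of $Q$ over $R$. It is
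finite over $Z$, and hence finitely generated over $R$. So we may choose $R$ such
that the finite-dimensional simple module $\overline\pi^Q$ is defined over its
residue field.

Let $\widehat Z$ be the completion of $Z$ at the annihilator of $\overline\pi$,
and put $\widehat{\mathcal H}=\mathcal H\otimes_Z\widehat Z$. Lifting idempotents,
we find a nonzero idempotent $e\in\widehat{\mathcal H}$ that kills every simple
$\mathcal H\otimes_Zk$-module other than $\overline\pi^Q$. The ring
$\widehat{\mathcal H}$ has no $\ell$-torsion, so $e$ acts nontrivially on some
simple $\widehat{\mathcal H}[1/\ell]$-module. This module is killed by a maximal
ideal of $\widehat Z[1/\ell]$, and every such ideal arises from a homomorphism of
$R$-algebras $\widehat Z\to\OO$. Extending scalars along it, we obtain an
irreducible quotient $\pi$ of $X\otimes_Z\CK$ with $e\pi^Q\neq0$.

Since $X$ is admissible over $Z$, the image $\CL$ of $X\otimes_Z\OO$ makes $\pi$
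integral. The idempotent $e$ is nonzero on $\CL^Q$, and hence on
$\CL^Q\otimes_\OO k$. Thus $\overline\pi^Q$ is a subquotient of the latter, and
$\overline\pi$ is a subquotient of $\CL\otimes_\OO k$.
\end{proof}

\begin{theorem}\label{thm:induction}
Let $P$ be a parabolic subgroup of $G$ with Levi subgroup $M$.
\begin{enumerate}
\item For every irreducible $k$-representation $\overline\sigma$ of $M$, the
representation $i_P^G\overline\sigma$ has length at most $C(n)$.
\item For every irreducible $k$-representation $\overline\pi$ of $G$, the Jacquet
module of $\overline\pi$ with respect to $P$ has length at most $|W|\,C(n)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:lift}, $\overline\sigma$ is a subquotient of a reduction
$\CL\otimes_\OO k$ of an integral irreducible representation $\sigma$ of $M$.
Parabolic induction is exact, and $i_P^G(\CL\otimes_\OO k)$ is a reduction of
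$i_P^G\sigma$. So (1) follows from Theorem~\ref{thm:reduction}.

For (2), embed $\overline\pi$ in a representation parabolically induced from an
irreducible cuspidal one. By the geometric lemma~\cite[II.2]{Vi}, the Jacquet
module of the latter is filtered by at most $|W|$ representations of $M$, each
parabolically induced from an irreducible representation. Now apply (1) to $M$,
which has the same absolute rank as $G$.
\end{proof}

\begin{corollary}
For every irreducible representation $V$ of $G$ over $\CK$ or over $k$, we have
$1\leq\dim\Hom_G(\CP,V)\leq C(n)$.
\end{corollary}
\begin{proof}
Only the upper bound over $k$ is not contained in Theorem~\ref{thm:generator}. It
follows from Lemma~\ref{lem:lift} and Theorem~\ref{thm:reduction}.
\end{proof}

\end{document}
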